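\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}

\title[Directly congruent planar sections]{On star bodies with directly congruent planar sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sections of convex bodies and star bodies, congruence}

\begin{document}

\begin{abstract}
Let $K$ and $L$ be convex bodies in $\E^d$, $d\ge3$, with the origin in their interior, or, more generally, star bodies with Lipschitz radial functions. Suppose that for every two-dimensional subspace $H$ some orientation preserving rigid motion of $H$, translations allowed, carries $K\cap H$ onto $L\cap H$. We prove that $K=L$ or $K=-L$. Nothing is assumed about the symmetries of the sections. The corresponding statement is known to fail for sections of every higher dimension, and for planar sections if reflections are allowed.
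\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the following question (see \cite[Problem 7.3, p.~289]{Ga}).

\begin{problem}\label{pr}
Suppose that two star bodies $K,L\subset\E^d$ have congruent sections $K\cap H$, $L\cap H$ by all subspaces $H$ of a given dimension $k$, $2\le k\le d-1$. Must $K$ be equal to $L$ or $-L$?
\end{problem}

Two subsets of $H$ are {\it congruent} if one is mapped onto the other by an orthogonal transformation of $H$ followed by a translation. They are {\it directly congruent} if the orthogonal transformation can be taken to be a rotation.

Myroshnychenko and Ryabogin \cite{MR} showed that the answer is affirmative for convex polytopes. Zhang \cite{Z} then found convex counterexamples for every $k\ge2$, and for $k\ge3$ their sections are even directly congruent. This leaves the case of directly congruent planar sections, which includes the orientation preserving problem in $\E^3$. Here the answer is known to be affirmative if the motions are rotations about the origin (Ryabogin \cite{R}). Convex bodies whose sections are translates are themselves translates \cite[Theorem 7.1.1]{Ga}. When rotations and translations are both allowed, the results for general bodies require assumptions on the diameters and on the symmetries of the sections; see \cite{ACR}, \cite{AC}, and the work of Golubyatnikov \cite{Go} on projections.

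We settle the remaining case for all convex bodies containing the origin in their interior. Every such body is a {\it Lipschitz star body}, i.e., its radial function is positive and Lipschitz on the unit sphere.

\begin{theorem}\label{th1}
Let $K$ and $L$ be Lipschitz star bodies in $\E^d$, $d\ge3$, such that $K\cap H$ and $L\cap H$ are directly congruent for every two-dimensional subspace $H$. Then $K=L$ or $K=-L$.
\end{theorem}

The difficulty lies in the translations. A translation changes a support function by a linear term, but it acts on a radial function nonlinearly, and polarity does not turn congruent sections into congruent projections. We deduce Theorem \ref{th1} from a local result, in which an arbitrarily small open set of planes suffices.

\begin{theorem}\label{th2}
Let $K$ and $L$ be Lipschitz star bodies in $\E^3$ and let $U\subset S^2$ be open. Assume that for every $\xi\in U$ the section $K\cap\xi^\perp$ is mapped onto $L\cap\xi^\perp$ by a direct rigid motion whose angle of rotation is not a multiple of $\pi$. Then all these sections are discs.
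\end{theorem}

In particular, if the sections of $K$ by an open set of planes through the origin have rotational symmetries of order at least three, about any centers, then they are discs. For projections this is false: Myroshnychenko, Ryabogin and Saroglou \cite{MRS} found non-spherical bodies all of whose planar projections have three-fold symmetry.

Our last result allows reflections.

\begin{theorem}\label{th3}
Let $K$ and $L$ be Lipschitz star bodies in $\E^d$, $d\ge3$, with congruent sections by all two-dimensional subspaces. If none of these sections has an axis of symmetry, then $K=L$ or $K=-L$.
\end{theorem}

We do not classify the counterexamples that use reflections, and we do not treat radial functions that are merely continuous. The idea of differentiating a family of equivalences between sections to obtain tangent polynomial vector fields was used by Ivanov, Mamaev and Nordskova \cite{IMN} for Banach's isometric subspace problem. The use of the Baire theorem to select the motions follows \cite{R} and \cite{MR}.

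Section 2 contains the auxiliary Lemmata. Theorem \ref{th2} is proved in Section 3, and Theorems \ref{th1} and \ref{th3} in Section 4.

\subsection{Notation}
The radial function of $K$ is $\rho_K$. A {\it form} is a homogeneous polynomial. A {\it Killing field} in the plane is an infinitesimal rigid motion. A property holds for {\it generic} $\xi$ if it holds outside a set of first category.

For $\xi\in S^2$ we write $a_\xi=a-(a\cdot\xi)\xi$, and we orient $\xi^\perp$ by $Jx=\xi\times x$. Given an orthonormal basis $e_1$, $e_2=Je_1$ of $\xi^\perp$, we identify $x=x_1e_1+x_2e_2$ with $z=x_1+ix_2$. Then $x=zn+\bar z\bar n$, where $n=(e_1-ie_2)/2$ lies on the {\it isotropic cone} $\{n\in\mathbb C^3: n\cdot n=0\}$. If $p$ is a form of degree $k$ on $\E^3$, the coefficient of $z^k$ in $p|_{\xi^\perp}$ is $p(n)$. A form vanishes on the isotropic cone exactly when it is divisible by $|x|^2$.

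\section{Definitions and Auxiliary Results}

The first Lemma is a variant of the theorems of Falconer and Gardner on chord functions at two points (see \cite[Chapters 5 and 6]{Ga}). We include a proof.

\begin{lemma}\label{two}
Let $C$ and $C+b$ be planar Lipschitz star bodies with
$$\rho_C^2(u)+\rho_C^2(-u)=\rho_{C+b}^2(u)+\rho_{C+b}^2(-u)\qquad\forall u\in S^1.$$
Then $b=0$ or $C+b=-C$.
\end{lemma}

\begin{proof}
Let $b\ne0$. Choose new coordinates in which $0$ and $-b$ become $p=(p_1,0)$ and $-p$, $p_1>0$, and let $D$ be the reflection of $C$ in the new origin. We must show that $C=D$. The radial functions about $q=\pm p$ satisfy
\begin{equation}\label{chord}
\rho_{C,q}^2(u)+\rho_{C,q}^2(-u)=\rho_{D,q}^2(u)+\rho_{D,q}^2(-u).
\end{equation}
Taking $u$ along the axis $l=\{x_2=0\}$, we get $C\cap l=D\cap l$.

Let $\sigma_q$ be the involution of $\partial C$ that exchanges the ends of the chords through $q$. By (\ref{chord}) it permutes the open arcs of $\partial C\setminus\partial D$. Each arc bounds one component of $(\operatorname{int}C\setminus D)\cup(\operatorname{int}D\setminus C)$. For either $q$, the area of this component is the integral of $\frac12|\rho^2_{C,q}-\rho^2_{D,q}|$ over the directions of the arc, so it is preserved by $\sigma_q$. Hence every arc has a finite orbit under $\tau=\sigma_p\sigma_{-p}$, and its ends are periodic points of $\tau$. For $x$ above $l$, two applications of the exterior angle theorem show that the line through $-p$ and $\tau x$ has smaller inclination than the line through $-p$ and $x$. The situation below $l$ is symmetric. So the ends of every arc lie on $l$.

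Thus, if $C\ne D$, the function $g=1_C-1_D$ has one sign above $l$ and, by (\ref{chord}), the opposite sign below. Hence $\int g/x_2\ne0$; the integral converges because the radial functions are Lipschitz and agree along $l$. On the other hand, (\ref{chord}) and polar coordinates about $\pm p$ give $\int g\,(x_1\mp p_1)/x_2=0$. Subtracting these two equalities, we obtain a contradiction.
\end{proof}

\begin{lemma}\label{curve}
Let $C$ be a planar Lipschitz star body whose boundary is almost everywhere tangent to a non-zero polynomial vector field. Then $\partial C$ is analytic outside a countable closed set. If, in addition, a non-zero Killing field is tangent to $\partial C$ at a dense set of points, then $C$ is a disc.
\end{lemma}

\begin{proof}
Write the field as $hZ_0$, where $Z_0$ has finitely many zeros. Discard these zeros, the singular points of the reduced curve $\Gamma=\{h=0\}$, and the isolated points of tangency of $Z_0$ with $\Gamma$. This is a finite set. Let $p\in\partial C$ be any other point.

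If $p\notin\Gamma$, or if $Z_0$ is tangent to $\Gamma$ near $p$, then $\partial C$ is almost everywhere tangent to $Z_0$ near $p$, and so is a trajectory of $Z_0$. Otherwise there are analytic coordinates $(s,t)$ near $p$ with $Z_0=\partial_s$ and $\Gamma=\{s=0\}$. On $\partial C\setminus\Gamma$ the coordinate $t$ is locally constant, so the simple curve $\partial C$, having left $\Gamma$, cannot return to it within the chart. Hence on each side of $p$ the curve lies in $\Gamma$ or in a trajectory, and $p$ is at worst an isolated singularity. This proves the first claim.

The Killing field is then tangent to every analytic arc, hence almost everywhere. So $\partial C$ lies in one of its orbits.
\end{proof}

The next statement is a form of the classical theorem on separately rational functions.

\begin{lemma}\label{rat}
Let $f$ be smooth and homogeneous of integer degree on an open cone in $\E^3$. Assume that its restrictions to an open set of two-dimensional subspaces meeting the cone are rational, of bounded degree. Then $f$ is rational on a smaller cone.
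\end{lemma}

\begin{proof}
Pass to an affine chart and take two pencils of the given lines as coordinate lines. Then $f(s,t)$ is rational in each variable separately. For a large $D$ and every $t$, the functions $s^j$, $s^jf(s,t)$, $0\le j\le D$, are linearly dependent. Let $r$ be their maximal rank. For $t$ in an interval, some $r\times r$ minor of the matrix of their values at fixed points $s_1,\dots,s_r$ is non-zero. Bordering this minor with one more function and a variable point $s$, we get a non-trivial relation $A+Bf=0$. Here $A$ and $B$ are polynomials in $s$ and in the rational functions $f(s_\nu,t)$. Since the powers of $s$ are independent, $B\ne0$.
\end{proof}

\begin{lemma}\label{forms}
Let $U\subset S^2$ be a spherical cap. For $\xi\in U$ let $R$ be the rotation of $\xi^\perp$ by an angle $\alpha(\xi)$, where $\alpha$ is continuous and $\sin\alpha\ne0$.

1) Let $q,q'$ be real forms of the same degree $j\in\{1,2\}$, not divisible by $|x|^2$, such that $q'\circ R=\lambda(\xi)q$ on $\xi^\perp$ for generic $\xi\in U$. Then $q,q'$ are multiples of $(\ell\cdot x)^j$, $(\ell'\cdot x)^j$, where $\ell,\ell'$ are unit vectors and $\ell'\ne\pm\ell$.

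2) Let $p,p'$ be real forms of degree $k$ with $p(n)=e^{ik\alpha}p'(n)$ for $\xi\in U$. Then either both forms are divisible by $|x|^2$, or $e^{ik\alpha}$ is identically $1$ or identically $-1$.
\end{lemma}

\begin{proof}
1) Since $R$ preserves no line, we only need to show that quadratic $q,q'$ have rank one. The trace and the determinant of $q|_{\xi^\perp}$ are the quadratic forms $\tau(\xi)=(\operatorname{tr}q)|\xi|^2-q(\xi)$ and $\delta(\xi)=(\operatorname{adj}q)(\xi)$. We have $\tau'=\lambda\tau$ and $\delta'=\lambda^2\delta$. Assume that $\delta\not\equiv0$.

If $\tau'/\tau$ is constant, then $q'$ is a constant multiple of $q$, and $R$ preserves $q|_{\xi^\perp}$. Then $q|_{\xi^\perp}$ is scalar for generic $\xi\in U$, and $q$ is divisible by $|x|^2$, which is excluded. Otherwise, $(\tau'/\tau)^2=\delta'/\delta$ shows that $\delta=c(e\cdot\xi)^2$, where $e\cdot\xi$ divides $\tau$. The first condition says that $e$ is the kernel of $q$. The second says that $q$ has zero trace on every plane containing $e$. Hence $q=0$, a contradiction.

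2) If $p'$ does not vanish on the cone, then $p/p'$ is a meromorphic function on the projective conic $n\cdot n=0$, of modulus one on an open set. So it is constant, and the constant is real because $p$ and $p'$ are.
\end{proof}

Finally, we introduce polar coordinates about a unit vector $\ell$. For $\xi\ne\pm\ell$ let $\iota$ be the angle between $\ell$ and $\xi$, and put
$$t=\frac{\ell\times\xi}{\sin\iota},\qquad t^*=\ell\times t,\qquad w=Jt=\cos\iota\;t^*+\sin\iota\;\ell .$$
Thus $t,w$ is a basis of $\xi^\perp$, and $t$ spans $\xi^\perp\cap\ell^\perp$. Primes refer to a second unit vector $\ell'\ne\pm\ell$. Analytic continuation gives the following principle.

\medskip
(B) {\it If a real analytic function on $S^2\setminus\{\pm\ell\}$ agrees on an open set with a real analytic function on $S^2\setminus\{\pm\ell'\}$, then it is bounded as $\iota\to0$.}

\section{Proof of Theorem \ref{th2}}

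Put $C_\xi=K\cap\xi^\perp$ and assume that some $C_\xi$, $\xi\in U$, is not a disc. Shrinking $U$, we may assume that none of them is. We will shrink $U$ repeatedly, always to a spherical cap.

\subsection{Main idea}
We consider pairs $(\xi,x)$ with $x\in\xi^\perp$, and let $y$ be the image of $x$ under the rigid motion. Turning the plane about $x$ keeps $x$ on $\partial K$, and turning it about $y$ keeps $y$ on $\partial L$. This gives two vector fields, $X$ and $V$, that preserve the family of sections. The proof has five steps.

{\it Step 1}. The commutator of $X$ and $V$ produces a polynomial vector field $Z$ tangent to $\partial C_\xi$. Its leading term does not vanish identically.

{\it Step 2}. We deduce that the motions depend smoothly on $\xi$.

{\it Step 3}. If $X$ and $V$ have a common first integral near infinity, the first terms of its expansion force the trajectories of $Z$ to be concentric circles; see Lemma \ref{int}.

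{\it Step 4}. An algebraic piece of $\partial K$ is planar or supplies such a first integral; see Lemma \ref{alg}.

{\it Step 5}. By the Frobenius theorem, either such a first integral exists or the sections are algebraic. In both cases we reach a contradiction.

\subsection{Proof}
{\it Step 1}. Fix a smooth frame $e_1,e_2$ on $U$. The centroid $c$ of $C_\xi$ and the moments
$$\mu_{jk}=\int_{C_\xi}(z-c)^j(\bar z-\bar c)^k$$
are Lipschitz in $\xi$, and so are the corresponding quantities $c'$, $\mu'_{jk}$ for $L$. Since $C_\xi$ is not a disc, after shrinking $U$ we have $\mu_{jk}\ne0$ for some $j>k$. The angle $\alpha$ of the motion satisfies $e^{i(j-k)\alpha}=\mu'_{jk}/\mu_{jk}$, and the motion takes $c$ to $c'$. So there are finitely many Lipschitz candidates for it. By the Baire theorem, on a smaller $U$ we have
$$L\cap\xi^\perp=T_\xi(C_\xi),\qquad y=T_\xi x=Rx+b,\qquad R=\cos\alpha+\sin\alpha\,J,$$
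where $\alpha$ and $b$ are Lipschitz and $\sin\alpha\ne0$.

Let $M=\{(\xi,x):\xi\in U,\ x\in\xi^\perp\}\cong U\times\mathbb R^2$. For $a\in\xi^\perp$ let $\nabla_a$ be the derivative along the motion in which $\xi$ has velocity $a$ and $x$ undergoes parallel transport on $S^2$. Let $\Theta=Jx\cdot\partial_x$ generate the rotations of $\xi^\perp$, and put $X=\nabla_{Jx}$, $X^\perp=\nabla_{-x}$. As a vector of $\E^3$, $x$ is constant along $X$ and has velocity $|x|^2\xi$ along $X^\perp$. We have the usual structure equations
$$[\Theta,X]=X^\perp,\qquad[X,X^\perp]=|x|^2\Theta .$$
The field that keeps $y\in\E^3$ constant is
$$V=\nabla_{Jy}-(\partial_{Jy}\alpha)\Theta-(R^{-1}\nabla_{Jy}b)\cdot\partial_x .$$
Thus the function $m(\xi,x)=1_K(x)=1_L(y)$ satisfies $Xm=Vm=0$ in the sense of distributions.

The coefficients of $X$ and $V$ are polynomials in $x$. Put $v=Jx$ and $u=\cot\alpha$. The leading part of $V$, obtained by setting $b=0$, is
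$$V^0=\cos\alpha\,X+\sin\alpha\,N,\qquad N=X^\perp-\omega\Theta,\qquad\omega=-\frac{\partial_{Jv}u+u\,\partial_vu}{1+u^2}.$$
The structure equations give
\begin{equation}\label{br}
[X,N]=\omega N+\A\Theta,\qquad \A=|x|^2+\omega^2-X\omega .
\end{equation}
Since $v$ is parallel along $X$, the quadratic form $\A$ is
\begin{equation}\label{A}
\A=\frac{\nabla^2u(v,Jv+uv)}{1+u^2}+\Big(1+\frac{|\nabla u|^2}{(1+u^2)^2}\Big)|v|^2 .
\end{equation}

\begin{lemma}\label{nonzero}
The distribution $\A$ does not vanish over any open subset of $U$.
\end{lemma}

\begin{proof}
If it does, the trace-free part of $\nabla^2u$ vanishes by (\ref{A}). This is the Cauchy--Riemann equation for $\nabla u$, so $u$ is smooth, and its solutions on the sphere are $u=c+e\cdot\xi$. For these, the Hessian is $c-u$ times the metric and $|\nabla u|^2=|e|^2-(u-c)^2$. The equation $\A=0$ becomes
$$cu^3+3cu+1+|e|^2-c^2=0 .$$
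If $e\ne0$, this holds for an interval of values of $u$, so $c=0$ and $1+|e|^2=0$. If $e=0$, it reads $(1+c^2)^2=0$. Both are impossible.
\end{proof}

Let $\Delta=x\wedge y$. By Cramer's rule there are polynomials $p_1,p_2$ in $x$ such that
\begin{equation}\label{Z}
Z=\Delta[X,V]-p_1X-p_2V
\end{equation}
contains no derivatives in $\xi$. Then $Z$ is a family of polynomial vector fields on the planes $\xi^\perp$, of degree at most $5$. By (\ref{br}), its part of degree $5$ is $\sin^2\alpha\,|x|^2\A\,\Theta$.

We have $Zm=0$, although $T_\xi$ is only Lipschitz. Indeed, $\xi\mapsto m(\xi,\cdot)$ is Lipschitz with values in $L^1$. The coefficients of $V$ at the $\xi$-derivatives are Lipschitz, and those at the $x$-derivatives are locally bounded. A Lipschitz function can be multiplied by a first derivative of a bounded function, and the Leibniz rule holds. So, after pairing with a test function of $x$, the usual computation gives $[X,V]m=X(Vm)-V(Xm)=0$.

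Write $Z=\sum Z_\nu(\xi)E_\nu$, where $\{E_\nu\}$ is a basis of the planar polynomial fields of degree at most $5$. Suppose that the distributions $E_\nu m(\xi_0,\cdot)$ are linearly independent for some $\xi_0$. Pairing $Zm=0$ with suitable test functions of $x$, we get a homogeneous linear system for the $Z_\nu$ with an invertible Lipschitz matrix. Hence $Z=0$ near $\xi_0$, contrary to Lemma \ref{nonzero}. Therefore every $\partial C_\xi$ is almost everywhere tangent to a non-zero polynomial field, and Lemma \ref{curve} applies to it.

\medskip
{\it Step 2}. Call $(\xi,x)\in M$ a {\it flag} if $x\in\partial K$. The flags form a space $\mathcal F\cong U\times S^1$. A flag is {\it regular} if $\rho_K$ is $C^\infty$ near $x/|x|$ and $\rho_L$ is $C^\infty$ near $y/|y|$. We claim that the open set of regular flags is dense. We will use the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Ke}: a residual subset of $U\times S^1$ meets a generic circle $\{\xi\}\times S^1$ in a residual set.

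Let $\mathcal F_k$ be the set of flags for which $\rho_K|_{\xi^\perp}$, as a function of the polar angle, has a holomorphic extension bounded by $k$ to the disc of radius $1/k$ about the angle of $x$. These sets are closed by Montel's theorem. By Lemma \ref{curve}, their union contains an open dense subset of every circle. Hence the union of their interiors is dense in $\mathcal F$. At an interior flag of $\mathcal F_k$ we pass to a central projection of $S^2$. There $\rho_K$ has bounded derivatives of every order along all lines with direction in an open interval. Then all its partial derivatives are bounded, and it is smooth. The same holds for $L$, and the claim follows.

Take $\xi_0$ for which the regular points are dense in $\partial C_{\xi_0}$. By Lemma \ref{curve}, no non-zero Killing field is tangent at all of them. So the normal components of a Killing field at some three regular points determine the field. Extend these points to smooth functions $x_j(\xi)\in\partial C_\xi$. The three equations $T_\xi x_j(\xi)\in\partial L$ have an invertible differential with respect to the motion. By the implicit function theorem, $T_\xi$ is smooth near $\xi_0$.

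From now on $T_\xi$ is smooth on $U$. By Lemma \ref{nonzero} we may assume that $\A$ is a non-zero form for every $\xi\in U$, and that the same is true for the family $T_\xi^{-1}$.

\medskip
{\it Step 3}. We first solve the linear equation that governs the expansions at infinity.

\begin{lemma}\label{coh}
Let $f,g$ be smooth functions on open subsets of $S^2$ such that
$$f(x)-g(Rx)=h(\xi,x)$$
on an open set of pairs $(\xi,x)\in M$ with $|x|=1$. Here $h(\xi,\cdot)$ is a trigonometric polynomial of degree at most $k$ with $h(\xi,-x)=(-1)^kh(\xi,x)$, its coefficients are smooth, and its mean value is a polynomial in $\xi$. Then, on a smaller open set, each of $f,g$ is a constant plus the restriction of a form of degree $k+2$.
\end{lemma}

\begin{proof}
We have $Xf=0$ and $V^0(g\circ R)=0$. So $Nf=h_1:=V^0h/\sin\alpha$, and (\ref{br}) gives
\begin{equation}\label{th}
\A\,\Theta f=Xh_1-\omega h_1,\qquad X^\perp f=h_1+\omega\,\Theta f .
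\end{equation}
The spherical gradient of $f$ is $\nabla f=(\Theta f)Jx+(X^\perp f)\xi$. Hence on each circle $\A\nabla f$ is the restriction of a vector-valued form of degree $k+3$. By Lemma \ref{rat}, on the sphere $\nabla f=\mathbf p/q$, where $\mathbf p$ is a vector-valued form, $q$ is a form not divisible by $|x|^2$, and they have no common factor. For generic $\xi$ the form $q|_{\xi^\perp}$ divides $\A$, so $\deg q\le2$. Likewise, $\nabla g=\mathbf p'/q'$.

For generic $\xi$, the poles of $\Theta f=\xi\cdot(x\times\mathbf p)/q$ on the complexified unit circle of $\xi^\perp$ are exactly the zeros of $q$, with multiplicities. Indeed, $x\cdot\mathbf p=0$, so at all but finitely many points of the curve $q=0$ we have $x\times\mathbf p\ne0$, and the numerator vanishes there for only one plane through $x$. Since $\Theta h$ has no poles, $q'\circ R$ is proportional to $q$.

Assume that $q$ is not constant. By Lemma \ref{forms} we may take $q=(\ell\cdot x)^j$ and $q'=(\ell'\cdot x)^j$, with $\ell'\ne\pm\ell$ and $Rt=t'$. The leading Laurent coefficient of $\Theta f$ at $t$ is
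$$\frac{\cos\iota\;t^*\cdot\mathbf p(t)+\sin\iota\;\ell\cdot\mathbf p(t)}{\sin^j\iota},$$
and it equals that of $\Theta g$ at $t'$. By (B), $t^*\cdot\mathbf p(t)\equiv0$. Since $\mathbf p(t)\not\equiv0$, (B) also gives $j=1$. The same applies to $\mathbf p'$, so $\ell\cdot\mathbf p(t)=\ell'\cdot\mathbf p'(t')$. At a generic $\xi$, the vectors $t$ and $t'$ are independent coordinates. Hence both sides equal a constant $c\ne0$.

It follows that $f-c\log|\ell\cdot x|$ and $g-c\log|\ell'\cdot x|$ have polynomial gradients. A closed polynomial $1$-form on $S^2$ has a polynomial primitive, so these functions are polynomials. Taking mean values in the equation, we find that $c\log(\sin\iota/\sin\iota')$ agrees on an open set with a polynomial in $\xi$. This contradicts (B).

Thus $q$ and $q'$ are constant, and $f,g$ are polynomials. By (\ref{th}), on an open set of great circles $\Theta f$ has degree at most $k+2$ and the parity of $k$. This gives the claim for $f$, and by symmetry for $g$.
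\end{proof}

An {\it integral at infinity} is a pair of functions $F,G$, each defined on the far part of an open cone in $\E^3$, with the following properties. The functions $F/|x|^2$ and $G/|x|^2$ are smooth in $x/|x|$ and $1/|x|$ up to $1/|x|=0$, where they equal $1$. Also, $F(x)=G(T_\xi x)$ for $(\xi,x/|x|)$ in a non-empty open set and large $|x|$.

\begin{lemma}\label{int}
If an integral at infinity exists, then there are $a\in\E^3$ and $a'=\pm a$ such that $T_\xi(a_\xi)=a'_\xi$ on an open subset of $U$.
\end{lemma}

\begin{proof}
Expand $F=|x|^2+F_1+F_0+F_{-1}+O(|x|^{-2})$, with $F_j$ homogeneous of degree $j$, and do the same for $G$. The terms of degree one give
\begin{equation}\label{one}
F_1(x)-G_1(Rx)=2b\cdot Rx .
\end{equation}
By Lemma \ref{coh}, $F_1=\kappa|x|+p(x)/|x|^2$ and $G_1=\kappa'|x|+p'(x)/|x|^2$, where $p,p'$ are cubic forms. The mean values in (\ref{one}) give $\kappa=\kappa'$. Replacing $F,G$ by $(\sqrt F-\kappa/2)^2$, $(\sqrt G-\kappa/2)^2$, we may assume that $\kappa=0$. On $\xi^\perp$,
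$$F_1=2\operatorname{Re}(Az^2/\bar z)-2\operatorname{Re}(\bar sz),$$
where
$$A=p(n),\qquad\bar s=-dp(n)\bar n,\qquad s=-\tfrac12d^2p(n)(\bar n,\bar n).$$
As a vector of $\xi^\perp$, $s$ is an even polynomial function of $\xi$. Define $A',s'$ from $p'$. Then (\ref{one}) says that $A=e^{3i\alpha}A'$ and $T_\xi s=s'$.

We claim that $p$ and $p'$ are divisible by $|x|^2$. If not, Lemma \ref{forms} shows that $\alpha$ is constant and $e^{3i\alpha}=\pm1$, so $R^2$ has order three. The term of degree zero in the expansion of $F(s+z)$, $z\in\xi^\perp$, is
$$\tilde F_0(z)=F_0(z)-|s|^2+2\operatorname{Re}\big(2As\,z/\bar z-A\bar s\,z^2/\bar z^2\big).$$
Since $F(s+z)=G(s'+Rz)$, we have $\tilde F_0=\tilde G_0\circ R$. Lemma \ref{coh} with $k=4$ gives $F_0=r(x)/|x|^6$ for a form $r$ of degree $6$, and similarly for $G_0$.

Now $\tilde F_0$ and $\tilde G_0$ are analytic functions of $(\xi,z)$ defined for all $\xi\in S^2$, and they depend only on the plane $\xi^\perp$, not on its orientation. As $\alpha$ is constant, the identity $\tilde F_0=\tilde G_0\circ R$ continues to all $\xi$. At $-\xi$ it reads $\tilde F_0=\tilde G_0\circ R^{-1}$. Hence $\tilde F_0$ is invariant under $R^2$, and its harmonics of orders $4$ and $2$ vanish:
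$$dr(n)\bar n=-p(n)\,dp(n)\bar n,\qquad\tfrac12d^2r(n)(\bar n,\bar n)=p(n)\,d^2p(n)(\bar n,\bar n).$$
These identities are homogeneous in $n$ and in $\bar n$, so they hold for all isotropic $n$. By polarization they remain true when $\bar n$ is replaced by an independent isotropic vector. Replacing it by $n$ and using Euler's formula, we get
$$6r(n)=-3p(n)^2,\qquad15r(n)=6p(n)^2 .$$
So $p(n)\equiv0$, and then $p'(n)\equiv0$. The claim is proved.

Thus $F_1=-2a\cdot x$ and $G_1=-2a'\cdot x$ for some $a,a'\in\E^3$, and $T_\xi(a_\xi)=a'_\xi$. It remains to show that $a'=\pm a$. Change the notation so that $F(a+x)=|x|^2+F_0(x)+F_{-1}(x)+O(|x|^{-2})$, and similarly for $G(a'+x)$. For $z\in\xi^\perp$ we have $a_\xi+z=a+z-(a\cdot\xi)\xi$, so
$$F(a_\xi+z)=|z|^2+\big[F_0(z)+(a\cdot\xi)^2\big]+\tilde F_{-1}(z)+O(|z|^{-2}),$$
where $\tilde F_{-1}(z)=F_{-1}(z)-(a\cdot\xi)\,dF_0(z)\xi$. The terms of degree zero in $F(a_\xi+z)=G(a'_\xi+Rz)$ give
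$$F_0(z)-G_0(Rz)=(a'\cdot\xi)^2-(a\cdot\xi)^2 .$$
By Lemma \ref{coh}, $F_0=Q/|x|^2$ and $G_0=Q'/|x|^2$ for quadratic forms $Q,Q'$, and $Q(n)=e^{2i\alpha}Q'(n)$. If both forms are scalar, then $a'\otimes a'-a\otimes a$ is a scalar matrix of rank at most two. So it vanishes, and $a'=\pm a$.

Otherwise neither form is scalar, and Lemma \ref{forms} shows that $\alpha$ is constant and $R^2=-I$. For $|z|=1$,
$$\tilde F_{-1}(z)=F_{-1}(z)-2(a\cdot\xi)Q(z,\xi).$$
Since $\tilde F_{-1}=\tilde G_{-1}\circ R$, Lemma \ref{coh} shows that $F_{-1}$ and $G_{-1}$ are polynomials on the sphere. Passing from $\xi$ to $-\xi$ as before, we see that $\tilde F_{-1}$ is invariant under $R^2=-I$. So for all unit vectors $\xi\perp z$, the product $2(a\cdot\xi)Q(z,\xi)$ equals the odd part of $F_{-1}$ at $z$, which does not depend on $\xi$. A product of two linear forms that is constant on a circle is zero. Hence every $z$ is parallel to $a$ or is an eigenvector of $Q$, unless $a=0$. As $Q$ is not scalar, $a=0$. In the same way, $a'=0$.
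\end{proof}

\medskip
{\it Step 4}. We now describe the algebraic pieces of $\partial K$.

\begin{lemma}\label{alg}
Let $\mathcal O$ be a non-empty open set of regular flags. Assume that the points of $\mathcal O$ over each $\xi$ lie on an algebraic curve of bounded degree. Then there are a non-empty open $\mathcal O_1\subset\mathcal O$ and polynomials $P,P'$ on $\E^3$ such that $P$ vanishes on $\mathcal O_1$ and one of the following holds over the projection of $\mathcal O_1$ to $U$.

1) $P$ and $P'$ have the leading form $|x|^r$, $r>0$, and $P'\circ T_\xi=P$.

2) $P=\ell\cdot x-c$ and $P'=\ell'\cdot x-c'$, where $c\ne0$, $\ell'\ne\pm\ell$, and $P'\circ T_\xi$ is proportional to $P$.
\end{lemma}

\begin{proof}
Choose an open product set in $\mathcal O$ whose arcs $\gamma_\xi$ lie on curves of degree at most $r$, with $r$ as small as possible. By the Baire theorem, for generic $\xi$ no subarc of $\gamma_\xi$ lies on a curve of lower degree. Then $\gamma_\xi$ determines, up to a factor, an irreducible polynomial $P_\xi$ of degree $r$. Near such $\xi$ the linear system for the coefficients of $P_\xi$ has a one-dimensional space of solutions, so we may take $P_\xi$ smooth in $\xi$. It is not homogeneous, since $\gamma_\xi$ is not radial.

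The field $X$ is tangent to $\mathcal O$, so $XP_\xi$ is divisible by $P_\xi$. As $X$ raises the degree of each homogeneous part by one, the quotient is a linear form. Hence $X$ annihilates the ratios of the homogeneous parts of $P_\xi$. These ratios are thus locally functions of $x\in\E^3$, and by Lemma \ref{rat} they are rational. Clearing denominators, we get a polynomial $P$ on $\E^3$ whose homogeneous parts have these ratios and no common factor. For generic $\xi$ their restrictions to $\xi^\perp$ have no common factor either, so $P|_{\xi^\perp}$ is proportional to $P_\xi$. In the same way the arcs $T_\xi\gamma_\xi$ give $P'$, and $P'\circ T_\xi=\lambda(\xi)P$ with a smooth $\lambda\ne0$.

The leading forms satisfy $P'_r\circ R=\lambda P_r$. So $XP_r=0$, and $NP_r$ is $P_r$ times a linear form. By (\ref{br}), $P_r$ divides $\A\,\Theta P_r$ on $\xi^\perp$. The operator $\Theta$ lowers by one the multiplicity of each linear factor other than $z$ and $\bar z$, so every such factor of $P_r|_{\xi^\perp}$ divides $\A$. Thus the product $q$ of the distinct irreducible factors of $P_r$ other than $|x|^2$ has degree at most two. If $q$ is constant, we normalize $P_r=P'_r=|x|^r$; then $\lambda=1$ and 1) holds. Otherwise, Lemma \ref{forms} allows us to assume that
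$$P_r=|x|^{2j}(\ell\cdot x)^k,\qquad P'_r=|x|^{2j}(\ell'\cdot x)^k,\qquad k\ge1,\quad\ell'\ne\pm\ell,\quad Rt=t' .$$

The polynomial $p_\xi(Y,S)=P(Yt+Sw)/\sin^k\iota$ and its analogue $p'_\xi$ have the same leading form $(Y^2+S^2)^jS^k$. So they differ by a translation of the variables. Write $x=\tilde x+\sigma\ell$, $\tilde x\perp\ell$. Let $D\ge2j$ be the degree of $P$ in $\tilde x$, let $\Pi(\tilde x,\sigma)$ be the part of $P$ of this degree, and let $\mu$ be the degree of $\Pi$ in $\sigma$. The coefficient of $Y^D$ in $p_\xi$ is $\Pi(t,S\sin\iota)/\sin^k\iota$. Its leading coefficient in $S$ is invariant under translations, and equals a non-zero function of $t$ times $\sin^{\mu-k}\iota$. By (B), $\mu\ge k$. Since $D+\mu\le2j+k$, we get $D=2j$ and $\mu=k$, and $\Pi(t,\cdot)$ is monic.

Let $c(t)$ be the mean of the roots of $\Pi(t,\cdot)$; it is a polynomial in $t$. The translation carries the line $S=c(t)/\sin\iota$ to the analogous line for $p'_\xi$. On this line
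$$p_\xi=P\big(Yt+c(t)\cot\iota\;t^*+c(t)\ell\big)/\sin^k\iota .$$
If this polynomial in $Y$ is not identically zero, its leading coefficient is invariant under translations. It is also a non-zero polynomial in $t$ and $\cot\iota$ divided by $\sin^k\iota$, which contradicts (B). So $P$ vanishes on the line. Since $P|_{\xi^\perp}$ is irreducible for generic $\xi$, we have $r=1$, and 2) holds.
\end{proof}

In case 1) the pair $P^{2/r}$, $(P')^{2/r}$ is an integral at infinity. In case 2) we call $\mathcal O_1$ {\it planar}.

\medskip
{\it Step 5}. We claim that an integral at infinity exists. Let $Z_1,Z_2$ be obtained from $[X,Z]$, $[V,Z]$ in the same way as $Z$ was obtained from $[X,V]$ in (\ref{Z}). These are polynomial fields on $\xi^\perp$ that annihilate $m$. Hence the polynomials $W_j=Z\wedge Z_j$ vanish on $\partial C_\xi$.

Suppose first that $W_1=W_2=0$ identically over an open subset of $U$. Then $X,V,Z$ span an involutive distribution wherever they are independent. Use the coordinates $\xi$, $x/|x|$, $\varepsilon=1/|x|$. The fields $\varepsilon X$, $\varepsilon V$, $\varepsilon^4Z$ are polynomial in $\varepsilon$, so they extend across $\varepsilon=0$, and so does the involutivity. Their $\partial_\varepsilon$-components are $O(\varepsilon^2)$. At $\varepsilon=0$ they become the fields $X$, $V^0$, $\sin^2\alpha\,\A\Theta$ on the set of pairs with $|x|=1$, and these are independent where $\A\ne0$.

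Near such a point the Frobenius theorem gives a common first integral $I=\varepsilon I_0$, where $I_0$ is smooth and non-zero. The restriction of $I_0$ to $\varepsilon=0$ is annihilated by $X$, $V^0$ and $\Theta$, so we may take it to be $1$. Since $XI=VI=0$, the function $I^{-2}$ is locally a function $F$ of $x\in\E^3$ and also a function $G$ of $y\in\E^3$. This is an integral at infinity.

So, if the claim fails, Lemma \ref{alg} applies over a dense open subset of $U$ and always gives case 2). Then the union of the planar sets is dense in $\mathcal F$. If two planar sets have overlapping projections to $U$, their planes are parallel, by Lemma \ref{forms} applied to $q=(\ell_1\cdot x)(\ell_2\cdot x)$. Hence, for generic $\xi$, a constant field is tangent to $\partial C_\xi$ at a dense set of points. This contradicts Lemma \ref{curve} and proves the claim.

By Lemma \ref{int} we may now assume that $T_\xi(a_\xi)=a'_\xi$ on $U$, with $a'=\pm a$. Then $|x-a|^2=|y-a'|^2$. This function is annihilated by $X$ and $V$, hence by $Z$. Thus $Z$ is tangent to the circles centered at $a_\xi$.

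Let $\mathcal O$ be the open set of regular flags at which $\partial C_\xi$ is not tangent to such a circle, and assume that $\mathcal O\ne\emptyset$. The non-zero polynomial field $Z$ vanishes on $\mathcal O$, so Lemma \ref{alg} applies. In case 1) we have $XP=VP=0$, hence $ZP=0$. Then $P|_{\xi^\perp}$ is constant on the circles centered at $a_\xi$, contrary to the definition of $\mathcal O$. In case 2) the signed distance from $a_\xi$ to the line $P=0$ is $(\ell\cdot a_\xi-c)/\sin\iota$. Up to sign it equals the signed distance from $a'_\xi$ to the line $P'=0$. As $\iota\to0$ we have $\ell\cdot a_\xi\to0$, while $c\ne0$, and this contradicts (B).

So $\mathcal O$ is empty. For generic $\xi$ the rotation field about $a_\xi$ is then tangent to $\partial C_\xi$ at a dense set of points, and $C_\xi$ is a disc by Lemma \ref{curve}. This contradiction proves Theorem \ref{th2}.

\section{Proofs of Theorems \ref{th1} and \ref{th3}}

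\subsection{Proof of Theorem \ref{th1}}
Let first $d=3$. The sections have equal areas. By Funk's theorem \cite[Theorem C.2.4]{Ga}, a continuous even function on $S^2$ with zero integrals over all great circles is zero. Hence
$$\rho_K^2(u)+\rho_K^2(-u)=\rho_L^2(u)+\rho_L^2(-u)\qquad\forall u\in S^2 .$$
Let $U$ be the open set of those $\xi$ for which $L\cap\xi^\perp$ is neither $K\cap\xi^\perp$ nor $-K\cap\xi^\perp$. By Lemma \ref{two}, for $\xi\in U$ the section $L\cap\xi^\perp$ is not a translate of $\pm K\cap\xi^\perp$. So the angle of the given motion is not a multiple of $\pi$, and by Theorem \ref{th2} both sections are discs. But congruent discs are translates. Therefore $U$ is empty.

For any $d\ge3$, we apply this in three-dimensional subspaces and find that $L\cap H=\pm K\cap H$ for every two-dimensional subspace $H$. If $L\ne K$ and $L\ne-K$, there are $u,v$ with $\rho_L(u)\ne\rho_K(u)$ and $\rho_L(v)\ne\rho_K(-v)$. A subspace $H$ containing $u$ and $v$ gives a contradiction. Theorem \ref{th1} is proved.

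\subsection{Proof of Theorem \ref{th3}}
Consider the set of subspaces in which the sections are directly congruent, and the set of those in which they are related by an orientation reversing motion. These closed sets cover the Grassmannian. They are disjoint, since no section has an axis of symmetry. By connectedness one of them is the whole Grassmannian. If it is the first, Theorem \ref{th1} applies.

Otherwise, restrict to a three-dimensional subspace. For each $\xi\in S^2$ there is a congruence with linear part $z\mapsto e^{i\beta}\bar z$, and $e^{i\beta}$ is unique up to the rotation group of $K\cap\xi^\perp$. This section is not a disc, so some moment $\mu_{jk}$, $j>k$, is non-zero near $\xi$, and there the order of the group divides $j-k$. By compactness, all these orders divide one integer $\nu\ge1$. Then $e^{i\nu\beta}$ is single-valued, and it is continuous because its graph is closed. It defines a nowhere vanishing section of the $2\nu$-th tensor power of the complex line bundle $TS^2$. This is impossible, since that bundle has Euler number $4\nu$. Theorem \ref{th3} is proved.

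\begin{remark}
If reflections are allowed without restriction, $K$ and $L$ need not even be congruent. The following modification of the example in \cite{Z} shows this, and answers the question at the end of that paper. Let $Q(u)=u_1^2-u_3^2$ on $S^2$, and let $\phi\ge0$ be a smooth function that is positive exactly on $(1-\delta,\infty)$, where $\delta>0$ is small. Put $p=\operatorname{sgn}(u_1)\phi(Q)$ and $q=\operatorname{sgn}(u_3)\phi(-Q)$. Let $f$ be a smooth even function supported in small caps about $(0,\pm1,0)$, whose only orthogonal symmetries are $\pm I$. For small $\varepsilon>0$ the functions
$$\rho_K=1+\varepsilon(f+p+q),\qquad\rho_L=1+\varepsilon(f+p-q)$$
define convex bodies, and $K\ne\pm L$. If $p$ or $q$ vanishes on a plane $H$, then $L\cap H=\pm K\cap H$. Any other plane misses the support of $f$, and the reflection in the top eigendirection of $Q|_H$ preserves $p$ and changes the sign of $q$. So all planar sections are congruent. Most of $\partial K$ and $\partial L$ lies on $S^2$, so an isometry of $K$ onto $L$ would be linear. It would then preserve $f$ and be equal to $\pm I$, which is impossible.
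\end{remark}

\begin{thebibliography}{MRS}

\bibitem[AC]{AC} M.~A.~Alfonseca and M.~Cordier, {\it Counterexamples related to rotations of shadows of convex bodies}, arXiv:1505.05817.

\bibitem[ACR]{ACR} M.~A.~Alfonseca, M.~Cordier and D.~Ryabogin, {\it On bodies with directly congruent projections and sections}, Israel J. Math. 215 (2016); arXiv:1412.2727.

\bibitem[Ga]{Ga} R.~J.~Gardner, {\it Geometric tomography}, second edition, Cambridge University Press, 2006.

\bibitem[Go]{Go} V.~P.~Golubyatnikov, {\it Uniqueness questions in reconstruction of multidimensional objects from tomography-type projection data}, Inverse and Ill-posed Problems Series, Utrecht, 2000.

\bibitem[IMN]{IMN} S.~Ivanov, D.~Mamaev and A.~Nordskova, {\it Banach's isometric subspace problem in dimension four}, Invent. Math. 233 (2023).

\bibitem[Ke]{Ke} A.~S.~Kechris, {\it Classical descriptive set theory}, Springer, 1995.

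\bibitem[MR]{MR} S.~Myroshnychenko and D.~Ryabogin, {\it On polytopes with congruent projections or sections}, Adv. Math. 325 (2018); arXiv:1611.09273.

\bibitem[MRS]{MRS} S.~Myroshnychenko, D.~Ryabogin and C.~Saroglou, {\it On convex bodies with rotationally symmetric planar projections}, arXiv:2609.27192.

\bibitem[R]{R} D.~Ryabogin, {\it On the continual Rubik's cube}, Adv. Math. 231 (2012), 3429--3444.

\bibitem[Z]{Z} N.~Zhang, {\it On bodies with congruent sections or projections}, J. Differential Equations 265 (2018); arXiv:1711.10445.

\end{thebibliography}

\end{document}
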